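\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{q}{Question}

\numberwithin{equation}{section}

\newcommand{\emphbf}[1]{\emph{\textbf{#1}}}
\newcommand{\Lotimes}{\otimes^{\mathbb{L}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
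\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\charac}{char}
\DeclareMathOperator{\projdim}{projdim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Der}{\mathcal{D}}

\begin{document}

\title{Undecidability of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every field there is a finite dimensional algebra for which no algorithm decides whether a given module has finite projective dimension.
\end{abstract}

\maketitle

\section{Introduction}

In 1960, Bass \cite{Bas60} publicised the problem of bounding the projective dimensions of the modules which have a finite projective resolution. For a finite dimensional algebra such a bound has a practical meaning. Every term of a minimal projective resolution can be computed by linear algebra, and the bound says when to stop computing. Jensen and Lenzing \cite{JL82} and Schofield \cite{Sch85} showed that a bound always exists if it is allowed to depend on the dimension of the module, but their arguments are not effective. This leads to the following question.

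\begin{q}
Is there an algorithm which decides whether a module over a finite dimensional algebra has finite projective dimension?
\end{q}

The answer is positive for each algebra of finite finitistic dimension. This covers monomial algebras \cite{GKK91}, algebras with radical cube zero \cite{GZH91} and algebras of representation dimension at most three \cite{IT05}. It also covers the algebras satisfying the (Fg) condition of support variety theory. These are Gorenstein, and their modules of finite projective dimension are those with trivial variety \cite{EHSST04}. The negative results known to us concern other problems. Anick \cite{Ani85} proved undecidability results for Hilbert series of finitely presented graded algebras, and Manolescu and Rozenblyum \cite{MR26} did so for equivalences of semifree differential graded algebras. We answer the Question in the negative, even for one fixed algebra.

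\begin{thm*}
Let $k$ be $\mathbb{Q}$ or $\mathbb{F}_p$. There is a finite dimensional $k$-algebra $A$ with the following properties.
\begin{enumerate}[(a)]
\item No algorithm decides whether a given finite dimensional $A$-module has finite projective dimension.
\item There is no computable function $\beta$ such that $\projdim_A L\leq \beta(\dim_k L)$ for all finite dimensional $A$-modules $L$ of finite projective dimension.
\item No algorithm decides whether a given finite dimensional $A$-module has finite complexity.
\end{enumerate}
\end{thm*}

Extension of scalars changes neither projective dimension nor complexity. The Theorem therefore holds over every field, already for modules given by matrices over the prime field.

One step of the method parallels the work of K\"ulshammer, Psaroudakis and Skarts\ae terhagen \cite{KPS}. They prove the derived invariance of support varieties by observing that a derived equivalence transports bimodules and their morphisms, compatibly with the action on complexes. We use a similar principle to construct algebras. On a noncommutative projective space attached to quantum $\mathfrak{gl}_2$, the cone of a central element kills the modules supported outside its zero set. Such cones increment, decrement and test a counter which is stored as the dimension of a simple module. Two derived equivalences turn these operations into bimodule complexes over a finite dimensional algebra. Projective resolutions over a trivial extension then run a counter machine.

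Part (b) forces $A$ to have infinite finitistic dimension, and we claim no priority for this consequence. We recall, without having been able to check the source, a 2026 announcement by OpenAI of a complex algebra of infinite finitistic dimension, built from a finitely presented group. According to that recollection it also uses modules which die late under an iterated derived tensor product, together with a reduction like Proposition~\ref{prop:reduction}. We regard that reduction as known, and prove it in full below. The contribution of this article is the counter of Section~\ref{sec:counters} and the resulting undecidability in every characteristic.

Section~\ref{sec:derived} contains the two homological tools. Section~\ref{sec:counters} constructs the counter, and Section~\ref{sec:projdim} proves the Theorem. The final section gives a consequence for simple modules and a small example.
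\smallskip

\textbf{Conventions and Notation:} In Section~\ref{sec:derived} the field $k$ is arbitrary. Afterwards it is $\mathbb{Q}$ or $\mathbb{F}_p$, and $K$ is an algebraic closure of $k$. Modules are left modules. Modules and bimodules over finite dimensional algebras are finite dimensional, and a module is given to an algorithm by the matrices of a fixed basis of the algebra. We write $\Der^b(A)$ for the bounded derived category of $A$. Derived tensor products of bimodule complexes are associative \cite[Lemma~2.4]{KPS} and commute with extension of scalars. A module has finite complexity if the dimensions of the terms of its minimal projective resolution are bounded by a polynomial. The order of $\zeta\in K^\times$ is its multiplicative order, which may be infinite.

\section{Derived equivalences and trivial extensions}\label{sec:derived}

In this section, we first move functors along a derived equivalence, so that they become bimodule complexes. We then relate the iterates of a bimodule complex to projective resolutions.

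\begin{defn}
Let $\cA$ be the category of noetherian objects of a $k$-linear locally noetherian Grothendieck category. Let $T\in\cA$ be such that $\bigoplus_i\Ext^i(T,N)$ is finite dimensional for all $N\in\cA$. An object $N$ is \emphbf{$T$-acyclic} if $\Ext^i(T,N)=0$ for $i>0$. We call $T$ a \emphbf{tilting object} if
\begin{enumerate}[(i)]
\item $T$ is $T$-acyclic,
\item $R=\End(T)^{\op}$ has finite global dimension, and
\item every bounded complex over $\cA$ which is killed by $\RHom(T,-)$ is exact.
\end{enumerate}
\end{defn}

In this situation $\RHom(T,-)\colon\Der^b(\cA)\to\Der^b(R)$ is an equivalence. The next statement is our counterpart of the commutative square in \cite[Theorem~3.5]{KPS}. By a complex of functors we mean one whose differentials are natural transformations.

\begin{prop}\label{prop:transport}
Let $T$ be a tilting object. Let $G^*$ be a bounded complex of $k$-linear endofunctors of $\cA$ such that every $G^jT$ is $T$-acyclic, and consider the complex of $R$-bimodules $M^*=\Hom(T,G^*T)$. Then every $T$-acyclic object $N$ has a finite resolution $T_*\to N$ with terms in $\add T$, and
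\[
M^*\Lotimes_R\Hom(T,N)\cong\RHom(T,G^*T_*)\qquad\text{in }\Der^b(R),
\]
where $G^*T_*$ denotes the total complex. If all $G^j$ are exact, the right hand side is isomorphic to $\RHom(T,G^*N)$.
\end{prop}

\begin{proof}
Choose a finite projective resolution $P_*$ of $\Hom(T,N)$. The functor $\Hom(T,-)$ identifies $\add T$ with the projective $R$-modules, and it is bijective on morphisms whose source lies in $\add T$. Hence $P_*\to\Hom(T,N)$ is the image of a complex $T_*\to N$ with $T_i\in\add T$. This augmented complex has $T$-acyclic terms and becomes exact under $\Hom(T,-)$. By (iii) it is exact.

For $T'\in\add T$ consider the map
\[
\Hom(T,G^jT)\otimes_R\Hom(T,T')\to\Hom(T,G^jT'),\qquad f\otimes g\mapsto G^j(g)\circ f.
\]
It is natural in $T'$ and in $G^j$. It is bijective for $T'=T$, and so for all $T'$. Thus $M^*\otimes_RP_*\cong\Hom(T,G^*T_*)$. The latter complex computes $\RHom(T,G^*T_*)$, since the terms of $G^*T_*$ are $T$-acyclic. If the $G^j$ are exact, then $G^*T_*\to G^*N$ is a quasi-isomorphism.
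\end{proof}

The \emphbf{trivial extension} $\Lambda\ltimes M$ of an algebra $\Lambda$ by a bimodule $M$ is the algebra $\Lambda\oplus M$ with $M^2=0$. We regard $\Lambda$-modules as modules over it on which $M$ acts as zero. Formulas of the following kind go back to Palm\'er and Roos \cite{PR73}; see also \cite{MY20}.

\begin{lem}\label{lem:trivial}
Let $\Lambda$ be a finite dimensional algebra, $M$ a $\Lambda$-bimodule, $A=\Lambda\ltimes M$ and $E=M\Lotimes_\Lambda-$. For every $\Lambda$-module $L$ we have
\[
\Lambda\Lotimes_AL\cong\bigoplus_{n\geq0}(E^nL)[n].
\]
\end{lem}

\begin{proof}
Grade $A$ by placing $\Lambda$ in degree $0$ and $M$ in degree $1$, and let $\langle1\rangle$ raise this internal degree by one. Let $N$ be a bounded above complex of projective $\Lambda$-modules, placed in internal degree $0$. Then $Q(N)=\Lambda\Lotimes_AN$ is the direct sum of its homogeneous parts $Q(N)_n$ with $n\geq0$. Applying $\Lambda\Lotimes_A-$ to the exact sequence
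\[
0\to(M\otimes_\Lambda N)\langle1\rangle\to A\otimes_\Lambda N\to N\to0
\]
gives a triangle $Q(EN)\langle1\rangle\to N\to Q(N)\to$. In internal degree $0$ it yields $Q(N)_0\cong N$. In internal degree $n\geq1$ it yields $Q(N)_n\cong Q(EN)_{n-1}[1]$. The formula follows by induction on $n$.
\end{proof}

\begin{prop}\label{prop:reduction}
Let $C$ be a finite dimensional algebra of finite global dimension, let $M^*$ be a bounded complex of $C$-bimodules, and put $F=M^*\Lotimes_C-$. There are a finite dimensional algebra $A$, a surjective homomorphism $A\to C$ and a constant $c$ such that the following hold for every $C$-module $L$.
\begin{enumerate}
\item $\projdim_AL<\infty$ if and only if $F^nL=0$ for some $n$.
\item If $F^nL\neq0$, then $\projdim_AL\geq2n$.
\item Every projective resolution $P_*$ of $L$ over $A$ satisfies
\[
\sum_{i\leq cn}\dim_kP_i\geq\dim_k\Ho^*(F^nL)\qquad\text{for all }n.
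\]
\end{enumerate}
\end{prop}

\begin{proof}
The statements are insensitive to shifting $M^*$, so assume that it lies in degrees $0,\dots,\ell$. Let $W$ be the path algebra of $0\to1\to\cdots\to\ell$ modulo all paths of length two. Its modules are the complexes of vector spaces in degrees $0,\dots,\ell$. The algebra $C'=W\otimes_kC$ has finite global dimension, and $M^*$ can be read as a single $C'$-$C$-bimodule $M'$.

The simple right $W$-module $k_\ell$ at the last vertex has the projective resolution
\[
0\to e_0W\to e_1W\to\cdots\to e_\ell W\to k_\ell\to0,
\]
whose maps are given by the arrows. Hence the $C$-$C'$-bimodule $M''=k_\ell\otimes_kC$ satisfies $M''\Lotimes_{C'}M'\cong M^*[\ell]$. Put
\[
\Lambda=C\times C',\qquad M=M'\oplus M'',\qquad A=\Lambda\ltimes M,\qquad E=M\Lotimes_\Lambda-.
\]
Then $E^{2n}L\cong(F^nL)[\ell n]$ for every $C$-module $L$.

Let $g=\gldim\Lambda$. The cohomology of $(E^nL)[n]$ lies in degrees between $-(g+1)n$ and $-n$. By Lemma~\ref{lem:trivial} it is a direct summand of the cohomology of $\Lambda\otimes_AP_*$. This gives (2), as well as (3) with $c=2(g+1)$. One direction of (1) follows from (2). Conversely, if $F^nL=0$, then the sum in Lemma~\ref{lem:trivial} is finite. As $g<\infty$, the complex
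\[
(A/\rad A)\Lotimes_AL\cong(\Lambda/\rad\Lambda)\Lotimes_\Lambda(\Lambda\Lotimes_AL)
\]
then has bounded cohomology. So $\projdim_AL<\infty$.
\end{proof}

\section{Counters}\label{sec:counters}

In this section we construct a finite dimensional algebra with modules indexed by the natural numbers, together with bimodule complexes which add one, subtract one and test for zero. We begin with an infinite dimensional algebra and apply Proposition~\ref{prop:transport} twice.

\begin{defn}
Let $S=k[q,q^{-1}]$. Let $H$ be the graded $S$-algebra generated by $x,y,u,v,z$ in degree one, subject to the relations that $z$ is central and
\begin{gather*}
uv=vu,\qquad xy-yx=z(v-u),\\
ux=qxu,\qquad vx=q^{-1}xv,\qquad uy=q^{-1}yu,\qquad vy=qyv.
\end{gather*}
For $\zeta\in K^\times$, a subscript $\zeta$ denotes base change along $S\to K$, $q\mapsto\zeta$.
\end{defn}

This is a form of quantum $\mathfrak{gl}_2$ (compare \cite{BW04}), homogenised in the manner of \cite{LS93}. It is an iterated Ore extension $S[z,u,v][x;\sigma][y;\sigma',\delta]$. Here $\sigma$ multiplies $z,u,v$ by $1,q^{-1},q$, and $\sigma'$ multiplies $z,u,v,x$ by $1,q,q^{-1},1$. The $\sigma'$-derivation $\delta$ kills $z,u,v$ and sends $x$ to $z(u-v)$. So the ordered monomials form an $S$-basis of $H$. Moreover, every $H_\zeta$ is a noetherian Artin--Schelter regular algebra with global dimension and Gorenstein parameter equal to $5$.

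The degree two elements
\[
s=uv-z^2\qquad\text{and}\qquad t=(1-q)xy+z(u+qv)-z^2-quv
\]
are central. For $s$ this is clear, and $t$ clearly commutes with $u$ and $v$. Furthermore,
\begin{align*}
tx-xt&=(1-q)zx(u-v)+(q-1)zx(u-v)=0,\\
ty-yt&=(1-q)z(v-u)y+(1-q)z(u-v)y=0.
\end{align*}

For $n\geq0$ put $c_{n,a}=(1+q+\dots+q^{a-1})(1-q^{n+1-a})$. Then $c_{n,0}=c_{n,n+1}=0$ and $c_{n,a+1}-c_{n,a}=q^a-q^{n-a}$. It follows that there is an ungraded $H$-module $V_n$ with $S$-basis $w_0,\dots,w_n$, on which $z$ acts as $1$ and
\[
uw_a=q^aw_a,\qquad vw_a=q^{n-a}w_a,\qquad xw_a=w_{a+1},\qquad yw_a=c_{n,a}w_{a-1}.
\]
Here $w_{-1}=w_{n+1}=0$. We set $V_{-1}=0$.

We use two operations on an $H$-module $N$. For a unit $\lambda$ of the ground ring, the module $N^\lambda$ is obtained by multiplying the actions of $u$, $v$ and $y$ by $\lambda$. The tensor product $N\otimes V_1$ over the ground ring is a module via
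\begin{equation}\label{eq:coproduct}
\begin{gathered}
z\mapsto z\otimes1,\qquad u\mapsto u\otimes u,\qquad v\mapsto v\otimes v,\\
x\mapsto x\otimes1+u\otimes x,\qquad y\mapsto z\otimes y+y\otimes v.
\end{gathered}
\end{equation}
Only the relation for $xy-yx$ needs a comment. Since $uy\otimes xv=yu\otimes vx$, the commutator of the last two operators is
\[
z(v-u)\otimes v+zu\otimes(v-u)=zv\otimes v-zu\otimes u,
\]
as required. We define three exact functors, each paired with a central element:
\[
G_+N=N\otimes V_1,\qquad G_-N=(N\otimes V_1)^{q^{-1}},\qquad G_0N=N,\qquad t_+=t_-=t,\quad t_0=s.
\]
The next lemma is the classical mechanism of translation functors, see \cite{BG80}.

\begin{lem}\label{lem:translation}
Let $n\geq0$, let $\zeta\in K^\times$ have order greater than $n+1$, and let $\epsilon\in\{+,-,0\}$. Then $G_\epsilon V_{n,\zeta}$ is the direct sum of the kernel of $t_\epsilon$ and a submodule on which $t_\epsilon$ is invertible. The kernel is isomorphic to $V_{n\pm1,\zeta}$ if $\epsilon=\pm$. If $\epsilon=0$, it is $V_{0,\zeta}$ for $n=0$ and zero for $n>0$.
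\end{lem}

\begin{proof}
Specialise $q$ to $\zeta$ and omit the subscript. The element $s$ acts on $V_n$ by $\zeta^n-1$, which settles the case $\epsilon=0$.

Suppose that $w\neq0$ is a vector in a module with $z=1$, and that $yw=0$, $uw=\lambda w$ and $vw=\lambda\zeta^mw$, where $\lambda\neq0$ and $0\leq m\leq n+1$. By induction, $yx^aw=\lambda c_{m,a}x^{a-1}w$ for $a\geq1$. So the vectors $x^aw$ span the submodule generated by $w$. They are nonzero for $0\leq a\leq m$, because $c_{m,a}\neq0$ for $1\leq a\leq m$. Evaluating $t$ on $w$ shows that it acts on this submodule by the scalar
\begin{equation}\label{eq:scalar}
(\lambda-1)(1-\lambda\zeta^{m+1}).
\end{equation}

In $V_n\otimes V_1$ the vector $w_0\otimes w_0$ is of this kind, with $(\lambda,m)=(1,n+1)$. If $n\geq1$, then $y$ maps the span of $w_1\otimes w_0$ and $w_0\otimes w_1$ into a line. A nonzero vector in the kernel is again of this kind, with $(\lambda,m)=(\zeta,n-1)$. The corresponding scalars \eqref{eq:scalar} are $0$ and $(\zeta-1)(1-\zeta^{n+1})\neq0$. Hence the two submodules intersect trivially.

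Their dimensions are at least $n+2$ and $n$, since the vectors $x^aw$ have distinct degrees for the grading $\deg(w_a\otimes w_b)=a+b$. As $\dim(V_n\otimes V_1)=2n+2$, both estimates are equalities, and $x^{m+1}w=0$ in both cases. Therefore
\[
G_+V_n\cong V_{n+1}\oplus V_{n-1}^{\zeta}\qquad\text{and}\qquad G_-V_n\cong V_{n+1}^{\zeta^{-1}}\oplus V_{n-1}.
\]
The same holds for $n=0$, where only the first submodule occurs. By \eqref{eq:scalar}, the element $t$ vanishes on $V_{n\pm1}$. It acts on $V_{n+1}^{\zeta^{-1}}$ by $(\zeta^{-1}-1)(1-\zeta^{n+1})\neq0$, and we have already seen that it is invertible on $V_{n-1}^\zeta$.
\end{proof}

Let $\qgr H_\zeta$ be the category of finitely generated graded $H_\zeta$-modules modulo the finite dimensional ones. Write $\cO(d)$ for the image of the shifted module $H_\zeta(d)$. We need the following special case of general results on noetherian Artin--Schelter regular algebras. Parts (1) and (2) are from \cite[Sections~3, 7 and~8]{AZ94}. Part (3) is the noncommutative Beilinson theorem \cite[Theorem~4.14]{MM11}.

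\begin{thm}\label{thm:beilinson}
The following hold in $\qgr H_\zeta$.
\begin{enumerate}
\item For $d\geq-4$ we have $\Hom(\cO,\cO(d))=(H_\zeta)_d$ and $\Ext^i(\cO,\cO(d))=0$ for $i>0$.
\item For a finitely generated graded module $N$ and $d\gg0$ we have $\Hom(\cO,N(d))=N_d$ and $\Ext^i(\cO,N(d))=0$ for $i>0$.
\item $\bigoplus_{i=0}^4\cO(-i)$ is a tilting object.
\end{enumerate}
\end{thm}

Let $R=(H_{i-j})_{0\leq i,j\leq4}$, a lower triangular matrix algebra which is free of finite rank over $S$. Then $R_\zeta$ is the opposite endomorphism algebra of the tilting object in (3). Let $X_n$ be the $R$-module of columns with five entries from $V_n$.

Each $G_\epsilon H$ is a graded $H$-bimodule, where $V_1$ is placed in degree zero and the right action is multiplication on the factor $H$. We obtain complexes of $R$-bimodules
\[
N_\epsilon^*\colon\quad\big((G_\epsilon H)_{i-j}\big)_{0\leq i,j\leq4}\xrightarrow{\ t_\epsilon\ }\big((G_\epsilon H)_{i-j+2}\big)_{0\leq i,j\leq4}
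\]
in degrees $-1$ and $0$. Their differential is the left action of $t_\epsilon$, and their terms are free of finite rank over $S$. For a complex $Z$ we abbreviate $Z^{\natural}=Z\oplus Z[1]$.

\begin{lem}\label{lem:fibre}
If $\zeta\in K^\times$ has order greater than $n+1$, then in $\Der^b(R_\zeta)$ we have
\[
N^*_{\pm,\zeta}\Lotimes_{R_\zeta}X_{n,\zeta}\cong X_{n\pm1,\zeta}^{\natural},\qquad
N^*_{0,\zeta}\Lotimes_{R_\zeta}X_{n,\zeta}\cong
\begin{cases}X_{0,\zeta}^{\natural}&\text{if }n=0,\\0&\text{if }n>0.\end{cases}
\]
\end{lem}

\begin{proof}
We again omit $\zeta$. We first claim that $H\otimes V_1$ is generated in degree zero. As $u$ and $v$ are invertible on $V_1$, the first three operators in \eqref{eq:coproduct} map $H_d\otimes V_1$ onto $zH_d\otimes V_1$, $uH_d\otimes V_1$ and $vH_d\otimes V_1$. Modulo these subspaces, the other two map it onto $xH_d\otimes V_1$ and $yH_d\otimes V_1$. This proves the claim. Comparing Hilbert series gives $G_\pm H\cong H^2$ as graded left modules.

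So the $G_\epsilon$ preserve finite generation. They also preserve finite dimensionality and commute with the degree shift. Hence
\[
G_\epsilon^*\colon\quad G_\epsilon(-)\xrightarrow{\ t_\epsilon\ }G_\epsilon(-)(2)
\]
is a complex of exact endofunctors of $\qgr H$. Let $T=\bigoplus_{i=0}^4\cO(-i)$. By Theorem~\ref{thm:beilinson}(1), both terms of $G_\epsilon^*T$ are $T$-acyclic and $\Hom(T,G_\epsilon^*T)=N_\epsilon^*$.

For a finite dimensional module $V$ with $z=1$, let $\widetilde V$ be the graded module with a copy of $V$ in each nonnegative degree. Then $z\colon\widetilde V\to\widetilde V(1)$ is an isomorphism in $\qgr H$. By Theorem~\ref{thm:beilinson}(2), the object $\widetilde V$ is therefore $T$-acyclic, and $\Hom(T,\widetilde V)$ is the column module $V^5$. Moreover $G_\epsilon\widetilde V=\widetilde{G_\epsilon V}$. Proposition~\ref{prop:transport} now identifies $N_\epsilon^*\Lotimes_RX_n$ with the complex
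\[
(G_\epsilon V_n)^5\xrightarrow{\ t_\epsilon\ }(G_\epsilon V_n)^5,
\]
and Lemma~\ref{lem:translation} finishes the proof.
\end{proof}

Over $\mathbb{Q}$ we could now fix $\zeta=2$. Over $\mathbb{F}_p$ every $\zeta$ has finite order, so the counter has a finite capacity. We therefore make $\zeta$ part of the module, and let every successful test for zero replace it by its $r$-th roots. In the next statement, algebras and bimodules are tacitly extended to $K$ where necessary.

\begin{prop}\label{prop:counter}
Let $r\neq\charac k$ be a prime. There are a finite dimensional $k$-algebra $B$ given by an acyclic quiver with relations, bounded complexes of $B$-bimodules $M_+^*$, $M_-^*$, $M_0^*$, and nonzero $K\otimes_kB$-modules $Y_n(\zeta)$ for $n\geq0$ and $\zeta\in K^\times$, with the following properties.
\begin{enumerate}
\item Put $Y_{-1}(\zeta)=0$. If $\zeta$ has order greater than $n+1$, then
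\[
M_\pm^*\Lotimes_BY_n(\zeta)\cong Y_{n\pm1}(\zeta)^{\natural},\qquad
M_0^*\Lotimes_BY_n(\zeta)\cong
\begin{cases}\bigoplus_{\xi^r=\zeta}Y_0(\xi)^{\natural}&\text{if }n=0,\\0&\text{if }n>0.\end{cases}
\]
\item From $n\geq0$ and $e\geq1$ one can compute a $B$-module $Y_{n,e}$ such that $K\otimes_kY_{n,e}$ is the direct sum of the $Y_n(\zeta)$ with $\zeta$ of order $r^e$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard $U=\operatorname{Spec}S$ as the complement of the divisor $D=\{0\}+\{\infty\}$ in $\PP^1_k$. In this proof $\cO$ is the structure sheaf of $\PP^1$.

We first extend $R$ to $\PP^1$. Choose $h\geq0$ bounding the pole orders along $D$ of the structure constants of $R$ in the monomial basis. For $i\geq j$ let $\cR_{ij}$ be the direct sum of copies of $\cO(h(i-j)^2D)$ indexed by the monomial basis of $H_{i-j}$. We have $ha^2+hb^2+h\leq h(a+b)^2$ for $a,b\geq1$. Thus $\cR=\bigoplus_{i\geq j}\cR_{ij}$ is a sheaf of $\cO$-algebras which restricts to $R$ on $U$, and $\cR_{ii}=\cO$. Let $e_0,\dots,e_4$ be its diagonal idempotents.

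Let $\cA$ be the category of coherent $\cR$-modules, and put $T=\cR\oplus\cR(1)$ and $B=\End(T)^{\op}$. We have $\Ext^i(\cR(d),N)=\Ho^i(\PP^1,N(-d))$. Since $\cR$ is a sum of line bundles of nonnegative degree, $T$ is $T$-acyclic. Since $\cO$ and $\cO(1)$ generate the derived category of $\PP^1$, a bounded complex killed by $\RHom(T,-)$ is exact. Finally,
\[
\Hom(\cR e_i(d),\cR e_j(d'))=\Ho^0(\PP^1,\cR_{ij}(d'-d)).
\]
This space is zero if $i<j$, or if $i=j$ and $d'<d$. It is $k$ if $(i,d)=(j,d')$. So $B$ is given by an acyclic quiver with ten vertices, and $T$ is a tilting object. The same holds after extending scalars to $K$. View $X_{n,\zeta}$ as a skyscraper sheaf at $\zeta$. It is $T$-acyclic, and we set $Y_n(\zeta)=\Hom(T,X_{n,\zeta})$.

Next we extend the complexes $N_\epsilon^*$. Take any vector bundle on $\PP^1$ extending the term in degree $-1$, and pass to the $\cR$-bimodule it generates inside its sheaf of rational sections. Do the same in degree $0$, with the image of the differential added. The results are coherent and torsion-free, hence locally free over $\cO$. They form a complex $\cN_\epsilon^*$ of $\cR$-bimodules which restricts to $N_\epsilon^*$ on $U$. In the same way $X_0$ extends to an $\cR$-module $\cX_0$ which is locally free over $\cO$. Let $\pi\colon\PP^1\to\PP^1$ be the $r$-th power map, and consider
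\[
\cN_\epsilon^*\otimes_{\cR}-\qquad\text{and}\qquad J\colon N\mapsto\cX_0\otimes_{\cO}\pi^*(e_0N).
\]
Twisting $\cN_\epsilon^*$ and $\cX_0$ by a large multiple of $D$ changes nothing over $U$. After such a twist, all these functors send $T$ to $T$-acyclic objects. Put
\[
\overline M{}_\epsilon^*=\Hom(T,\cN_\epsilon^*\otimes_{\cR}T),\qquad M_\pm^*=\overline M{}_\pm^*,\qquad M_0^*=\Hom(T,JT)\Lotimes_B\overline M{}_0^*.
\]
As $\gldim B<\infty$, we may represent $M_0^*$ by a bounded complex of bimodules. These constructions commute with extension of scalars, so we may verify (1) over $K$.

The objects of $\add T$ are locally projective over $\cR$. So Proposition~\ref{prop:transport} gives
\[
\overline M{}_\epsilon^*\Lotimes_BY_n(\zeta)\cong\RHom(T,\cN_\epsilon^*\Lotimes_{\cR}X_{n,\zeta}).
\]
Locally at $\zeta$, the module $R_\zeta$ is resolved by multiplication with $q-\zeta$ on $\cR$. Since the terms of $\cN_\epsilon^*$ are torsion-free, it follows that $\cN_\epsilon^*\Lotimes_{\cR}R_\zeta\cong N^*_{\epsilon,\zeta}$. Therefore
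\[
\cN_\epsilon^*\Lotimes_{\cR}X_{n,\zeta}\cong N^*_{\epsilon,\zeta}\Lotimes_{R_\zeta}X_{n,\zeta},
\]
and the right hand side was computed in Lemma~\ref{lem:fibre}.

The functor $J$ is exact. The sheaf $e_0X_{0,\zeta}$ is the one-dimensional skyscraper at $\zeta$, and $\pi$ is \'etale over $U$. Hence $JX_{0,\zeta}\cong\bigoplus_{\xi^r=\zeta}X_{0,\xi}$. Proposition~\ref{prop:transport} turns this into
\[
\Hom(T,JT)\Lotimes_BY_0(\zeta)\cong\bigoplus_{\xi^r=\zeta}Y_0(\xi).
\]
This proves (1).

For (2), let $\Phi\in S$ be the $r^e$-th cyclotomic polynomial. Its roots in $K$ are simple, and they are the elements of order $r^e$. So $Y_{n,e}=\Hom(T,X_n/\Phi X_n)$ has the required decomposition. After trivialising $\cO(1)$ on $U$, its underlying space is $(X_n/\Phi X_n)^2$, and each basis element of $B$ acts by a $2\times2$ matrix over $R$ which does not depend on $n$ or $e$. The formulas defining $V_n$ thus compute $Y_{n,e}$.
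\end{proof}

\section{Projective dimension}\label{sec:projdim}

In this section we connect two counters to a finite control and prove the Theorem. A convenient model of computation is Conway's FRACTRAN, a reformulation of Minsky's register machines \cite{Min67}.

\begin{defn}
A \emphbf{program} is a finite list of positive rational numbers. One \emphbf{step} of the program replaces a positive integer $N$ by $fN$, where $f$ is the first entry of the list such that $fN$ is an integer. The program \emphbf{halts} on $N$ if, starting from $N$, it reaches an integer for which there is no such entry.
\end{defn}

\begin{thm}[\cite{Con87}]\label{thm:conway}
There is a program for which the set of positive integers on which it halts is undecidable.
\end{thm}

We can now state the precise form of our main result.

\begin{thm}\label{thm:main}
For every program there are a finite dimensional $k$-algebra $A$ and a computable sequence of $A$-modules $L_1,L_2,\dots$ such that the following hold.
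\begin{enumerate}
\item If the program halts on $N$, then $L_N$ has finite projective dimension.
\item Otherwise $L_N$ has infinite projective dimension and infinite complexity.
\end{enumerate}
\end{thm}

\begin{proof}
We first rewrite the program as a machine with two counters. Let $m\geq2$ be a common denominator of its entries, and write $N=mj+i$ with $0\leq i<m$. For an entry $f$, the number $fN$ is an integer if and only if $fi$ is. Call $i$ \emph{live} if there is such an entry. In that case take the first one and put $a_i=fm$ and $b_i=fi$. One step sends $N$ to $N'=a_ij+b_i$.

The machine has states $p_0,\dots,p_{m-1}$, and a further state $p_i'$ for each live $i$. Its transitions are as follows.
\[
\begin{array}{c|c|c|c|l}
\text{source}&\text{first counter}&\text{second counter}&\text{target}&\\\hline
p_i&\text{subtract }1&\text{add }0&p_{i+1}&i<m-1\\
p_{m-1}&\text{subtract }1&\text{add }1&p_0&\\
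p_i&\text{test}&\text{add }0&p_i'&i\text{ live}\\
p_i'&\text{add }a_i&\text{subtract }1&p_i'&i\text{ live}\\
p_i'&\text{add }b_i&\text{test}&p_0&i\text{ live}
\end{array}
\]
A transition applies only if each counter it subtracts from is positive and each counter it tests is zero. In every configuration at most one transition applies. From $(p_0;N,0)$ the machine runs to $(p_i;0,j)$. If $i$ is not live, it stops there. Otherwise it continues through $(p_i';0,j)$ and $(p_i';a_ij,0)$ to $(p_0;N',0)$. We call this a \emph{round}. Thus the machine stops if and only if the program halts on $N$.

Choose a prime $r\neq\charac k$ which exceeds all entries of the program. Attach to the counters \emph{levels} $d_1,d_2\geq1$, and raise the level of a counter by one whenever an executed transition tests it. Start with $d_1=d_2=e$, where $e$ is minimal with $r^e>N+1$. We claim that the values $n_1,n_2$ of the counters always satisfy
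\begin{equation}\label{eq:capacity}
n_1+1<r^{d_1}\qquad\text{and}\qquad n_2+1<r^{d_2}.
\end{equation}
Suppose that a round starts at $(p_0;N,0)$ with both levels equal to $d$ and $N+1<r^d$. Before its test, the first counter is at most $N$. Afterwards it is at most $N'$ and has level $d+1$, and $N'+1\leq r(N+1)<r^{d+1}$. The second counter never exceeds $N$. At the end of the round both levels equal $d+1$. The claim follows by induction on the number of rounds.

We now realise the machine by a bimodule complex. Take $B$ and $M_\epsilon^*$ from Proposition~\ref{prop:counter}. Let $C$ be the product of copies of $B\otimes_kB$ indexed by the states. Its quiver is acyclic, so $\gldim C<\infty$. Assign $M_-^*$ to ``subtract $1$'' and $M_0^*$ to ``test''. To ``add $a$'' assign a bounded complex representing the $a$-th derived tensor power of $M_+^*$, which is $B$ for $a=0$. For each transition, form the tensor product over $k$ of the two assigned complexes. Let $C$ act on it from the right through the factor of the source, and from the left through the factor of the target. Let $M^*$ be the direct sum over all transitions, and put $F=M^*\Lotimes_C-$.

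Say that an object of $\Der^b(K\otimes_kC)$ \emph{represents} a configuration $(p;n_1,n_2)$ with levels $d_1,d_2$ if it is a nonempty finite direct sum of shifts of modules
\[
Y_{n_1}(\zeta_1)\otimes_KY_{n_2}(\zeta_2)
\]
over the factor $p$, where $\zeta_1$ has order $r^{d_1}$ and $\zeta_2$ has order $r^{d_2}$. Consider such a module for a configuration reached by the machine. By the K\"unneth formula, each summand of $M^*$ acts separately on the two tensor factors. By \eqref{eq:capacity}, this action is described by Proposition~\ref{prop:counter}(1).

A transition with source other than $p$ gives zero. So does a transition which subtracts from an empty counter or tests a nonempty one. An applicable transition gives a direct sum of at least two shifted modules of the above form, with the new state and the new values. Their levels are also correct, because for $d\geq1$ all $r$-th roots of an element of order $r^d$ have order $r^{d+1}$. Hence $F$ sends an object representing a configuration to zero if the machine stops there. Otherwise it sends it to an object which represents the next configuration and has at least twice as many summands.

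Let $L_N$ be the $C$-module $Y_{N,e}\otimes_kY_{0,e}$ over the factor $p_0$. It is computable from $N$ by Proposition~\ref{prop:counter}(2), and $K\otimes_kL_N$ represents the initial configuration. If the program halts on $N$, then $F^nL_N=0$ for some $n$. If it does not, then $\dim_k\Ho^*(F^nL_N)\geq2^n$ for all $n$. Let $A$ be the algebra which Proposition~\ref{prop:reduction} attaches to $C$ and $M^*$. Parts (1) and (3) of that proposition give both assertions.
\end{proof}

\begin{proof}[Proof of the Theorem]
Apply Theorem~\ref{thm:main} to the program of Theorem~\ref{thm:conway}. Parts (a) and (c) are immediate. For a given integer $b$, linear algebra decides whether $\projdim_AL\leq b$: compute a $b$-th syzygy of $L$ and test whether a surjection from a free module onto it splits. A function as in (b) would thus give an algorithm as in (a).
\end{proof}

\section{What else does the construction give?}

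In this section we record two further consequences. If the algebra is allowed to vary, the problem is undecidable already for simple modules.

\begin{cor}
No algorithm decides, given a finite dimensional $k$-algebra and a one-dimensional module over it, whether that module has finite projective dimension.
\end{cor}

\begin{proof}
Take $A$ and $L_N$ as in the proof of the Theorem, and form the one-point extension $\left(\begin{smallmatrix}A&L_N\\0&k\end{smallmatrix}\right)$. The simple module at the new vertex has first syzygy $L_N$. The minimal projective resolution of $L_N$ over the extension is its minimal projective resolution over $A$.
\end{proof}

The mechanism behind Theorem~\ref{thm:main} is already visible for a single counter which only counts down.

\begin{ex}
Let $k=\mathbb{Q}$ and specialise $q$ to $2$. Then $R$ becomes an algebra $C$ with five simple modules, and $X_n$ becomes a $C$-module of dimension $5(n+1)$. Let $F$ be given by the two-term complex $N_-^*$. By Lemma~\ref{lem:fibre}, after extension of scalars, $F^jX_n$ is a direct sum of $2^j$ shifts of $X_{n-j}$ for $j\leq n$, and $F^{n+1}X_n=0$. The proof of Proposition~\ref{prop:reduction}, with $\ell=1$, produces an algebra $A$ with fifteen simple modules such that
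\[
2n\leq\projdim_AX_n<\infty\qquad\text{for all }n\geq0.
\]
\end{ex}

Our argument controls the resolutions of the modules which encode configurations, and it gives no information about the remaining modules. It therefore leaves open whether finite global dimension, the Gorenstein property or the (Fg) condition can be decided for a given finite dimensional algebra.

\end{document}
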